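# Partially loop-erased walks, loop soups and Brownian loop-catchers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We erase a beta-distributed proportion of the loops of a random walk, in chronological order, and show that the erased loops come from a loop soup of intensity $\lambda\in(0,1]$. In the plane, the erased walk converges as a curve. The limit is the only random curve that becomes a Brownian excursion when the loops of an independent Brownian loop soup of intensity $\lambda$ are inserted as it meets them. This extends the Lawler–Werner decomposition of Brownian motion to all possible intensities, and gives the Brownian loop-catchers a canonical order of traversal.

## 1 Introduction and notations

Lawler and Werner conjectured in [LW04] that planar Brownian motion can be rebuilt from $\mathrm{SLE}_2$, the scaling limit of loop-erased random walk [LSW04]. One runs along the curve, and goes around each loop of an independent Brownian loop soup of intensity 1 on first meeting it. This was proved for ranges by Sapozhnikov and Shiraishi [SS18], and for paths by Berestycki and Sauzedde [BS26]. Both proofs take the limit of an exact identity for random walks.

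In [Cai26], Cai showed that the statement about ranges has an analogue for every intensity $\lambda\in(0,1]$, and for no larger one. There is a random continuum, unique in law, whose union with the loops that it meets is a Brownian trace. He called it the Brownian loop-catcher. The three-dimensional case is treated in [CLS26]. These results concern sets. For $\lambda<1$ the loop-catcher is not an arc, and the set does not tell in which order it should be traversed. As noted in [CLS26] after Theorem 1.2, this leaves open the convergence of loop-catchers as curves.

We solve this problem in the plane, for a new discrete path whose range is the random-walk loop-catcher. For every $\lambda\in(0,1]$, there is exactly one law on curves for which the Lawler–Werner procedure at intensity $\lambda$ produces a Brownian excursion. It is conformally invariant, and it is the scaling limit of an explicit partial loop erasure of simple random walk (Proposition 6). The erasure is monotone in $\lambda$, so loop-catchers of different intensities can be nested.

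The main difficulty is uniqueness, since for $\lambda<1$ there is no SLE path with which to identify the limit. We use Cai's Green function test, which determines the laws of sets, and apply it conditionally on the future of the Brownian path. This recovers the curve piece by piece, provided that the tip of the curve is never a cut point of its past.

We begin with the discrete erasure and the conditional law of the walk given the erased path. We then take subsequential limits and prove the property of the tip. Uniqueness comes next, and the last section collects the consequences.

Throughout, $\lambda\in(0,1]$, $D$ is a bounded Jordan domain and $a\ne b$ are points of $\partial D$. Curves are taken modulo increasing reparametrization, with the usual uniform distance. For a curve $\gamma$ from $a$ to $b$ in $\overline D$, we put
$$F_t=\partial D\cup\gamma[0,t].$$
The letter $c$ denotes positive constants that may change from line to line.

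Let $p_t$ be the planar heat kernel and $\mathbb P^t_{x,y}$ the Brownian bridge of duration $t$. For an open set $O$, let $\mu^O_{x,y}$ be the restriction of $\int_0^\infty p_t(x,y)\mathbb P^t_{x,y}\,dt$ to paths in $O$. Its mass is the Green function $G_O(x,y)$, and we call the normalized measure the *bridge in $O$*. In a simply connected domain, the bridge converges to the Brownian excursion when its endpoints tend to two distinct prime ends.

We write $\mu$ for the measure on unrooted oriented Brownian loops in $D$. Marking one or two times of a loop according to Lebesgue measure turns $\mu$ into
$$\int\mu^D_{x,x}\,dx\qquad\text{or}\qquad\iint\mu^D_{x,y}\otimes\mu^D_{y,x}\,dx\,dy.\tag{1}$$
The soup $\mathcal L$ is a Poisson process of intensity $\lambda\mu$. It has finitely many loops of diameter larger than any given positive number. All these objects are conformally invariant up to time change (see [LW04, Law05]).

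If $m_O(K,A)$ is the $\mu$-mass of the loops in $O$ that meet both $K$ and $A$, we set
$$\chi_O(K,A)=\mathbf 1_{K\cap A=\emptyset}\,e^{-\lambda m_O(K,A)}.$$
This is the probability that $A$ is avoided by $K$ and by all the soup loops in $O$ that meet $K$.

Let $\sigma(\ell)$ be the first time at which $\gamma$ meets the loop $\ell$.

**Lemma 1.** *Fix $\gamma$. Almost surely, the times $\sigma(\ell)$ of the loops of $\mathcal L$ meeting $\gamma$ are distinct, and each such loop visits $\gamma(\sigma(\ell))$ only once.*

*Proof.* Points are polar, so $\mu(\sigma=t)=0$ for each $t$. This gives the first claim. For the second, root the loop uniformly. Two visits would be separated by a rational time $q$. But then $\gamma(\sigma(\ell))$ is the first point of $\gamma$ on $\ell[0,q]$. This point is determined by $\ell[0,q]$, and is polar for the rest of the loop. ∎

We may therefore insert each of these loops into $\gamma$ at time $\sigma(\ell)$, with no ambiguity about order or roots. The diameters of the loops tend to 0, so the result is a curve $\Xi(\gamma,\mathcal L)$. We say that a random curve $\gamma$ from $a$ to $b$ is **$\lambda$-catching** if, for an independent soup $\mathcal L$, the curve $\Xi(\gamma,\mathcal L)$ is a Brownian excursion from $a$ to $b$ in $D$. Conformal maps preserve this property.

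## 2 Partial loop erasure

Let $Q$ be a substochastic matrix of spectral radius less than 1 on a finite set $\Lambda$, and let $G_\Lambda=(I-Q)^{-1}$. The weight $Q(\omega)$ of a path is the product of the weights of its steps. In this section $a,b\in\Lambda$, $G_\Lambda(a,b)>0$, and $\omega$ is a random path from $a$ to $b$ with law $Q(\omega)/G_\Lambda(a,b)$.

Define coefficients $w_\lambda(j)\ge0$ by
$$(1-z)^{-\lambda}=\sum_{j\ge0}w_\lambda(j)z^j,\qquad\text{so that}\qquad\sum_{j=0}^kw_\lambda(j)w_{1-\lambda}(k-j)=1.$$
We go along $\omega$ while keeping a set $F$ of vertices, which is initially empty. On arriving at a vertex $x$ (starting with $a$), we proceed as follows.

- If $x\notin F$, let $k$ be the number of future returns of $\omega$ to $x$ before it next hits $F$ or ends. Choose $j\in\{0,\dots,k\}$ with probability $w_\lambda(j)w_{1-\lambda}(k-j)$. Erase the path up to its $j$-th return to $x$, and add $x$ to $F$.
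- In all cases, keep the next step, if there is one.

The kept steps form a path $\eta$ from $a$ to $b$, the *$\lambda$-erasure* of $\omega$. For $\lambda=1$ this is the usual loop erasure. For $\lambda<1$, a kept loop protects every later loop that touches it away from its own root.

Let $x_1,x_2,\dots$ be the distinct vertices of $\eta$ in order of appearance. Put $\Lambda_i=\Lambda\setminus\{x_1,\dots,x_{i-1}\}$ and $g_i=G_{\Lambda_i}(x_i,x_i)$. Let $k_i$ be the number of returns of $\eta$ to $x_i$ between its first visit to $x_i$ and its next exit from $\Lambda_i$ (or its end). Recall that the discrete loop measure gives a rooted loop $\ell$ of length $|\ell|$ the mass $Q(\ell)/|\ell|$.

**Proposition 1.** *The $\lambda$-erasure has law*
$$\mathbb P(\eta)=\frac{Q(\eta)}{G_\Lambda(a,b)}\prod_iw_{1-\lambda}(k_i)\,g_i^{\lambda}.$$
*Given $\eta$, the path $\omega$ and its erased portions can be sampled as follows. Take an independent discrete loop soup of intensity $\lambda$. Root each loop in $\Lambda_i$ that visits $x_i$ at a uniformly chosen visit to $x_i$. Insert these loops, in uniform random order, at the first visit of $\eta$ to $x_i$.*

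*Proof.* The portion $\ell_i$ erased at $x_i$ is a loop in $\Lambda_i$, possibly trivial, with $j_i$ returns to $x_i$. Conversely, any path $\eta$ and any such loops $(\ell_i)$ come from exactly one path $\omega$ and one sequence of choices. The loops $\ell_{i'}$ with $i'>i$ avoid $x_1,\dots,x_i$, so the number $k$ found at $x_i$ is $j_i+k_i$. Hence
$$\mathbb P(\eta,(\ell_i))=\frac{Q(\eta)}{G_\Lambda(a,b)}\prod_iw_{1-\lambda}(k_i)\prod_iw_\lambda(j_i)Q(\ell_i).$$
Let $f_i$ be the total weight of the loops at $x_i$ in $\Lambda_i$ with exactly one return, so that $g_i=(1-f_i)^{-1}$. Summing over $\ell_i$ gives $\sum_jw_\lambda(j)f_i^j=g_i^\lambda$. This proves the formula. It also shows that, given $\eta$, the $\ell_i$ are independent with laws $g_i^{-\lambda}w_\lambda(j_i)Q(\ell_i)$.

The soup loops inserted at different vertices are independent as well. Those at $x_i$, once rooted, form a Poisson process in which a loop $\ell$ with $j$ returns has intensity $\lambda Q(\ell)/j$. The total intensity is $\lambda\log g_i$. Their concatenation therefore equals a given loop $\ell$ with $j$ returns with probability
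$$g_i^{-\lambda}Q(\ell)\sum_{p\ge0}\frac{\lambda^p}{p!}\sum_{\substack{n_1+\dots+n_p=j\\ n_1,\dots,n_p\ge1}}\frac1{n_1\cdots n_p}=g_i^{-\lambda}Q(\ell)\,w_\lambda(j).\qquad∎$$

The last computation is the classical splitting of loops at a vertex (see [ChLJ14, Law18]). On the line, Lupu [Lup18] obtained perturbed Brownian motions by a related concatenation of loops, at every intensity.

**Proposition 2.** *The erasures of a given path can be coupled for all $\lambda$ so that, for $\lambda\le\lambda'$, every step kept at $\lambda'$ is kept at $\lambda$.*

*Proof.* The variable $j$ is binomial with $k$ trials and a success probability of law $\mathrm{Beta}(\lambda,1-\lambda)$, equal to 1 when $\lambda=1$. It is thus stochastically increasing in $k$ and in $\lambda$. Attach one uniform variable to each vertex, and use the quantile coupling.

Suppose that both algorithms arrive at $x$ at the same time, with sets $F'\subset F$, where primes refer to $\lambda'$. Let $d$ and $d'$ be the times at which they resume. If $x\in F$, nothing is erased at $\lambda$. Otherwise $k\le k'$, so $j\le j'$. In both cases $d\le d'$.

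The loops erased later at $\lambda$ avoid $x=\omega_{d'}$. So the step starting at $d'$ is kept by both algorithms, and we still have $F'\subset F$ when they arrive at time $d'+1$. We conclude by induction. ∎

**Remark 1.** By Proposition 1, the range of $\eta$ is the random-walk loop-catcher of [Cai26, Theorem 1.3]. Cai realizes this set as the range of a path built by a recursion over layers of loops, and reinserts the soup layer by layer. We do not claim that the two paths have the same law. What we need is that the loops are inserted into $\eta$ at their first hitting times.

## 3 Subsequential limits

Take $\Lambda=D\cap n^{-1}\mathbb Z^2$, with simple random walk killed on leaving $\Lambda$, and endpoints $a_n,b_n$. Let $X^n$ be the linear interpolation of $\omega$, each step lasting $1/(2n^2)$, and let $\eta^n$ be its $\lambda$-erasure. We assume that
$$X^n\text{ converges in law to the Brownian excursion }(X_t)_{0\le t\le\tau}\text{ from }a\text{ to }b,\tag{2}$$
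uniformly and together with its duration. This is the standard invariance principle when, for instance, $D$ is the unit square, $a$ and $b$ are the midpoints of opposite sides, and $a_n,b_n$ are nearest vertices.

Build $X^n$ from $\eta^n$ and an independent soup $\mathcal L^n$ as in Proposition 1. Let $\mathcal T^n$ be the closed set of times left after removing the open interval occupied by each inserted loop. The loops of $\mathcal L^n$ of duration at least $\delta$ converge to those of $\mathcal L$ for every $\delta>0$ [LT07]. So $(X^n,\mathcal T^n,\mathcal L^n)$ is tight, with the Hausdorff topology for $\mathcal T^n$. Let $(X,\mathcal T,\mathcal L)$ be a subsequential limit. We may suppose that the convergence is almost sure.

Each gap of $\mathcal T$ in $[0,\tau]$ is a limit of gaps of $\mathcal T^n$, so $X$ takes the same value at its two ends. Hence
$$\gamma(t)=X\big(\max(\mathcal T\cap[0,t])\big)$$
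is continuous. The same formula parametrizes $\eta^n$, and these parametrizations converge uniformly to $\gamma$. Indeed, let $t_n\to t$. If $t$ lies in a gap, the ends of the gap containing $t_n$ converge. If $t\in\mathcal T$, the point of $\mathcal T^n$ nearest to $t_n$ tends to $t$. In particular $\gamma$, as an unparametrized curve, is independent of $\mathcal L$.

As in [SS18, BS26], we have to exclude loops that narrowly miss the discrete path.

**Lemma 2.** *Fix $\delta>0$. Let $S$ be a connected subset of $n^{-1}\mathbb Z^2$ of diameter at least $\delta$. The mass of the loops in $\Lambda$ of duration at least $\delta$ that come within $\varepsilon$ of $S$ without meeting it is $O(\varepsilon^{1/4})$, uniformly in $S$ and in $n\ge1/\varepsilon$.*

*Proof.* Consider rooted loops with $k\ge2\delta n^2$ steps. By invariance under change of root, we may assume at the cost of a constant factor that the close approach occurs in the first third of the loop.

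A free walk started within $\varepsilon$ of $S$ travels a distance $\sqrt\varepsilon$ without hitting $S$ with probability $O(\varepsilon^{1/4})$, by the Beurling estimate [LL10]. It fails to travel this far in $k/3$ steps with probability $O(\varepsilon)$. The last third of the walk closes the loop with conditional probability at most $c/k$. The mass is thus at most $c\,\varepsilon^{1/4}n^2\sum_{k\ge2\delta n^2}k^{-2}$. ∎

**Proposition 3.** *Almost surely, $X=\Xi(\gamma,\mathcal L)$, and the inserted loops occupy exactly the gaps of $\mathcal T$. In particular, $\gamma$ is $\lambda$-catching. Moreover, $\mathcal T$ has Lebesgue measure zero.*

*Proof.* Cut $\eta^n$ at the successive times when it has moved by $\delta$, and at its end. The number of cuts is tight. Apply Lemma 2, conditionally on $\eta^n$, to the initial segments ending at the cuts. With probability tending to 1 as $n\to\infty$ and then $\varepsilon\to0$, every loop of duration at least $\delta$ that is within $\varepsilon$ of such a segment meets it.

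It follows that a loop $\ell\in\mathcal L$ meeting $\gamma$ is a limit of inserted loops, so it occupies a gap $(g,d)$. Conversely, each gap is occupied by a limit of inserted loops, which is a loop of $\mathcal L$ meeting $\gamma$.

Suppose that $\gamma(s)\in\ell$ for some $s<g$, and that $\gamma$ is not constant on $[s,g]$. For small $\delta$ and large $n$, some cut then falls after $s$ and strictly before $\eta^n$ first meets the approximating loop. This is the event just excluded. So $\ell$ is inserted at its first hitting time, and Lemma 1 identifies its root. This proves $X=\Xi(\gamma,\mathcal L)$.

Let $K$ be the range of $\gamma$, and let $D_\delta$ be the set of points of $D$ at distance more than $\delta$ from $\partial D$. Take $x\in D_\delta$. Since $K$ is connected to $\partial D$, each dyadic scale between $\operatorname{dist}(x,K)$ and $\delta$ contributes at least a constant to $\mu^D_{x,x}(\ell\cap K\ne\emptyset)$. The inserted loops have expected total duration at most $\mathbb E\tau<\infty$. By (1),
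$$\mathbb E\int_{D_\delta}\log^+\frac1{\operatorname{dist}(x,K)}\,dx<\infty.$$
Hence the expected number of squares of the $\varepsilon$-grid in $D_\delta$ that meet $K$ is $o(\varepsilon^{-2}/|\log\varepsilon|)$.

The time spent by $X$ in a grid square in $D_\delta$ has second moment $O(\varepsilon^4|\log\varepsilon|)$, and there are $O(\varepsilon^{-2})$ such squares. By the Cauchy–Schwarz inequality, the expected time spent in those that meet $K$ tends to 0. Since $X(\mathcal T)=K$ and $\delta$ is arbitrary, $\mathcal T$ is negligible. ∎

By Lemma 1, we also get
$$X(g,d)\cap F_g=\emptyset\quad\text{for every gap }(g,d)\text{ of }\mathcal T.\tag{3}$$

The erasure looks into the future, but only through the visits to vertices already kept. This leaves a Markov property in the limit. For $t_0<t_1<t_2$, call *outer data* the collection
$$\mathcal O=\big(t_0,\ \mathcal T\cap[0,t_0],\ X|_{[0,t_1]},\ X(t_2+\cdot)\big).$$

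**Lemma 3.** *Consider the measure*
$$\mathbb P(dX,d\mathcal T)\,dt_0\,dt_1\,dt_2\ \mu^{D\setminus F_{t_0}}_{X(t_1),X(t_2)}(d\xi),$$
*restricted to $0<t_0<t_1<t_2<\tau$ and to the event that $\zeta=X|_{[t_1,t_2]}$ avoids $F_{t_0}$. Its image under $(\mathcal O,\zeta,\xi)$ is symmetric in $\zeta$ and $\xi$. Equivalently, given $\mathcal O$, the path $\zeta$ is a bridge in $D\setminus F_{t_0}$.*

*Proof.* Work first on the lattice, at lattice times. Fix a possible value of $\mathcal T^n\cap[0,t_0]$, and let $F$ be the set of vertices visited at those times. Given $\omega$, the probability of this value depends only on the path up to $t_0$ and on the sequence of its later visits to $F$. Indeed, these determine the numbers $k$ at the vertices of $F$. By the proof of Proposition 1, the way an erased portion splits into soup loops depends only on $j$.

This probability is therefore unchanged if a later piece $\zeta$ avoiding $F$ is exchanged with a path $\xi$ that has the same endpoints and also avoids $F$. The product $Q(\omega)Q(\xi)$ is unchanged too. This is the discrete symmetry.

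Now use bounded continuous test functions which vanish unless all durations are at most $1/\delta$, and $\zeta,\xi$ last at least $\delta$ and stay at distance $\delta$ from $F_{t_0}$. The normalized sums over times converge to integrals. We have $\mathcal T^n\cap[0,t_0]\to\mathcal T\cap[0,t_0]$ whenever $t_0\notin\mathcal T$. By the local limit theorem and the invariance principle for bridges, the sum over $\xi$ converges to a constant multiple of the Brownian path measure. So the symmetry holds in the limit for these test functions, and they determine the measure. ∎

## 4 Bubbles

We keep the subsequential limit of the previous section. Our aim is the following property of its tip.

**Proposition 4.** *Almost surely, $F_t\setminus\{\gamma(t)\}$ is connected for every $t$.*

Call a time interval $(u,v)$ a *bubble* if:

- $u\in\mathcal T$ and $X(u)=X(v)\in D$;
- $X(u,v)$ lies in a component $U$ of $D\setminus F_u$;
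- both ends of $X(u,v)$ tend to the same prime end of $U$.

Note that $U$ is simply connected. We say that the bubble is *kept* if $\gamma$ is not constant on it.

Two bubbles are nested or disjoint: if $u\le u'<v$, then $X(v)\in F_{u'}$, which forces $v'\le v$. The union $(u,v)$ of a strictly increasing sequence of bubbles $(u_k,v_k)$ is again a bubble. Its two ends have the same prime end because $X(u_k)=X(v_k)\in U$. So every bubble lies in a maximal one, and maximal bubbles are disjoint.

**Lemma 4.** *Almost surely, no bubble is kept.*

If there were kept bubbles of size 1, there would be of order $r^{-2}$ kept bubbles of conformal size $r$. Each would use up a capacity of order $r^2$, which cannot happen at every scale. For another nonexistence result at a critical exponent, see [BW96].

*Proof.* Fix $o\in D$ and $\delta>0$. Define a measure $N$ on configurations with a marked bubble by
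$$N[f]=\mathbb E\sum f(u,v),$$
where the sum is over the maximal bubbles with $o\in U$ and $\operatorname{dist}(o,F_u)\ge\delta$. Let $\varphi$ map $U$ conformally onto the upper half-plane $\mathbb H$, sending $o$ to $i$ and the prime end of the bubble to 0. On $[u,v]$, put $Z=\varphi(X)$ and $\Gamma=\varphi(\gamma)$. Let $J$ be the closed disc of radius $1/2$ about $i$, and let $H$ be the event that $Z$ hits $J$.

Every maximal bubble is counted, and satisfies $H$, for some rational $o$ and $\delta$. So it suffices to show that
$$N(H,\ \sup|\Gamma|>0)=0.\tag{4}$$

We start with two bounds. By Koebe's distortion theorem, $\varphi^{-1}(J)$ is at distance at least $c\delta$ from $\partial U$. The expected number of disjoint displacements of $X$ of a given size within a compact subset of $D$ is finite. Hence $N(H)<\infty$.

Next, let $h$ be the minimum of 1 and the decrease, between times $u$ and $v$, of the logarithm of the conformal radius of $D\setminus F_t$ seen from $o$. The maximal bubbles are disjoint, and this radius is at least $\delta$ at the start of each one counted. So the sum of their values $h$ is bounded, and $N[h]<\infty$. Therefore
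$$N(h\ge s)=o(1/s)\qquad(s\to0).\tag{5}$$
A simply connected subdomain of the unit disc that contains 0 and omits a point of modulus $1-y$ has conformal radius at most $1-y^2/(2-y)^2$ at 0. Thus $h\ge c(\Im z)^2$ whenever $\Gamma$ visits a point $z$ with $|z|\le1/4$.

We now apply Lemma 3 inside a bubble. For $0\le r<\rho$, let $s_r$ be the first time in $[u,v]$ at which $|\Gamma|=r$, so that $s_0=u$. Let $\alpha_\rho$ and $\alpha'_\rho$ be the first and last times at which $|Z|=\rho$, and let $Z^\rho$ be the piece of $Z$ between them. Define
$$E_{r,\rho}=\{s_r<\alpha_\rho<\alpha'_\rho,\ X[\alpha_\rho,\alpha'_\rho]\cap F_{s_r}=\emptyset\}.$$
We claim that:

(∗) Under $N$ restricted to $E_{r,\rho}$, given $\varphi$, $\gamma|_{[0,s_r]}$ and the endpoints of $Z^\rho$, the path $Z^\rho$ is a time-changed bridge in $\mathbb H\setminus\Gamma[u,s_r]$.

To see this, weight the measure of Lemma 3 by
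$$\varepsilon^{-3}\sum\mathbf 1\{s_r<t_0<s_r+\varepsilon,\ \ \alpha_\rho<t_1<\alpha_\rho+\varepsilon,\ \ \alpha'_\rho-\varepsilon<t_2<\alpha'_\rho\},$$
summing over the bubbles counted by $N$. Since $\zeta$ avoids $F_{t_0}$, the outer data decide which intervals starting before $t_0$ and ending after $t_2$ are bubbles. They also decide which of these is maximal. So the weight, the map $\varphi$ and $\gamma|_{[0,s_r]}$ are functions of $\mathcal O$, and the symmetry persists.

Take bounded test functions, continuous in $\zeta$ and $\xi$, which vanish unless these paths have durations in $[\delta',1/\delta']$ and stay at distance $\delta'$ from $F_{s_r}$. Only bubbles making a displacement of size $\delta'/2$ away from $\partial D$ contribute, and their number is integrable. Letting $\varepsilon\to0$, dominated convergence gives the symmetry for the piece $X[\alpha_\rho,\alpha'_\rho]$. This is (∗), by conformal invariance.

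The remaining estimates take place in $\mathbb H$. For $|x|,|y|\le1/4$,
$$\mu^{\mathbb H}_{x,y}(\text{the path hits }J)\asymp\Im x\,\Im y.\tag{6}$$
Brownian motion started at $x$ and killed on $\mathbb R$ reaches modulus $R\ge2|x|$ with probability at most $c\,\Im x/R$. It reaches modulus $r\le|x|/2$ with probability at most $cr/|x|$.

Fix $M\ge2$ and $r<1/(4M)$. Say that $Z$ is *regular* if:

(a) all its points of modulus $r$ have imaginary part at least $r/M$;

(b) $Z^{Mr}$ avoids $\{|z|\le r\}$.

Consider paths from $x$ to $y$ that hit $J$, where $|x|=|y|=r/2$. Up to time reversal, such a path violates (a) by visiting a point of modulus $r$ and height less than $r/M$, and then $J$. These paths have mass at most
$$c\,\frac{\Im x}r\cdot\frac rM\,\Im y.$$
Up to time reversal, it violates (b) by visiting modulus $Mr$, then modulus $r$, then $J$. These paths have mass at most
$$c\,\frac{\Im x}{Mr}\cdot\frac1M\cdot r\,\Im y.$$
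By (6), and by (∗) for $E_{0,r/2}$, we get
$$N(H,\ Z\text{ is not regular})\le\frac cM\,N(H).\tag{7}$$

Suppose now that $Z$ is regular and $\sup|\Gamma|>Mr$. By (b), $s_r\notin[\alpha_{Mr},\alpha'_{Mr}]$. Since $|\Gamma|$ exceeds $Mr$ after $s_r$, we must have $s_r<\alpha_{Mr}$. So $E_{r,Mr}$ holds, and $\Im\Gamma(s_r)\ge r/M$ by (a).

For $|x|=|y|=Mr$, the map $z\mapsto z+r^2/z$ and the formula for $G_{\mathbb H}$ give
$$G_{\mathbb H\setminus\{|z|\le r\}}(x,y)\ge c\,\frac{\Im x\,\Im y}{M^2r^2}.$$
By (∗) and (6), the conditional probability of $H$ on $E_{r,Mr}$ is at most $cM^2r^2$. Combining this with (7),
$$N(H,\ \sup|\Gamma|>Mr)\le\frac cM\,N(H)+cM^2r^2\,N\big(h\ge c\,r^2/M^2\big).$$
By (5), the last term tends to 0 with $r$. Letting $r\to0$ and then $M\to\infty$ proves (4). ∎

To pass from bubbles to cut points, we need a crude consequence of the disconnection estimate.

**Lemma 5.** *Almost surely, the following holds for every $y\in D$ and every continuum $F$ containing $y$ and $\partial D$. There are only finitely many intervals $(u,v)$ with $X(u)=X(v)=y$ and $X(u,v)\cap F=\emptyset$.*

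*Proof.* By absolute continuity on compact subintervals of $(0,\tau)$, we may consider Brownian motion killed on $\partial D$. Take an annulus in $D$ with radii $r$ and $\delta$, where $\delta$ is fixed and $r$ is small. A crossing is a piece of the path that runs inside the annulus from the inner circle to the outer one.

Given the earlier crossings, a crossing fails to separate the two circles with probability $O(r^\theta)$, for some $\theta>0$ (see [Law05]). After each crossing, another one occurs with probability at most $1/2$. So there are $k$ non-separating crossings with probability $O(r^{k\theta})$. Choose $k>2/\theta$ and sum over centres in $r\mathbb Z^2$. The sum tends to 0 with $r$.

On the other hand, the intervals in the statement are disjoint. Any $k$ of them give $k$ non-separating crossings of such an annulus around $y$, for some rational $\delta$ and all small $r$. ∎

*Proof of Proposition 4.* Since $X$ meets $\partial D$ only at its ends, we need only consider $y=\gamma(t)\in D$. Suppose that $y$ is a cut point of $F_t$. Let $t_1$ be the first visit of $\gamma$ to $y$. Then $F_{t_1}\setminus\{y\}$ is connected, and the rest of $F_t\setminus\{y\}$ consists of the excursions $\gamma(u,v)$ away from $y$ during $[t_1,t]$.

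Say that such an excursion is *free* if it avoids $F_u$. By (3), when $\gamma(u,v)$ avoids $F_u$ or $F_{t_1}$, so does $X(u,v)$. By Lemma 5, only finitely many excursions avoid $F_{t_1}$. These include all the excursions outside the component of $F_t\setminus\{y\}$ containing $\partial D$. There is at least one such excursion, and the first of them is free.

Let $(u,v)$ be the first free excursion. Then $y$ is not a cut point of $F_u$, since otherwise the same argument would give an earlier one. It follows that the component $U$ of $D\setminus F_u$ containing $X(u,v)$ has a single prime end at $y$. Indeed, a crosscut joining two of them would close up at $y$ into a Jordan curve separating $F_u\setminus\{y\}$ (see [Pom92, Chapter 2]). So $(u,v)$ is a kept bubble, which contradicts Lemma 4. ∎

## 5 Uniqueness

We use the following result of Cai ([Cai26], where it is stated in Section 1.4). Let $O$ be a bounded Jordan domain, and let $(x_k,y_k)$ be finitely many pairs of distinct points of $O$, with repetitions of pairs allowed. Then there is a random compact set $A\subset O$ such that, for every compact $K\subset\overline O$,
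$$\mathbb E\,\chi_O(K,A)=\prod_k\frac{G_{O\setminus K}(x_k,y_k)}{G_O(x_k,y_k)}.\tag{8}$$
The next lemma is his Green function test, in the form that we need.

**Lemma 6.** *Let $V$ be a bounded open set with simply connected components, and let $K$ be a random continuum not contained in $V$. The numbers $\mathbb E\,\chi_V(K,A)$, for compact $A\subset V$, determine the law of $K\cap V$.*

*Proof.* By conformal invariance, (8) holds in each component of $V$. Taking unions of independent sets $A$ in different components, it holds in $V$, for pairs whose two points lie in the same component. By Fubini's theorem, we know all the joint moments of the bounded variables $G_{V\setminus K}(x,y)$, where $x\ne y$ are rational points. So we know their joint law.

These variables determine $K\cap V$. Indeed, every point of a nondegenerate continuum is regular for it. Hence a point $z\in V$ belongs to $K$ if and only if $G_{V\setminus K}(x,y)\to0$ as $x\to z$, for every rational $y$. ∎

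By Propositions 3 and 4 in a square, and by conformal invariance, every $(D,a,b)$ carries a $\lambda$-catching curve with the property of Proposition 4.

**Proposition 5.** *All $\lambda$-catching curves from $a$ to $b$ in $D$ have the same law.*

*Proof.* Fix a small $\varepsilon>0$. To each point $z$, assign an open disc $\Delta(z)$ of radius $\varepsilon$ centred within $\varepsilon/2$ of $z$. We take these discs from a fixed countable family whose boundary circles avoid $b$.

*The exploration.* Let $\gamma$ be any $\lambda$-catching curve, parametrized by $[0,1]$ independently of $\mathcal L$, and let $X=\Xi(\gamma,\mathcal L)$. We define times $0=t_0<t_1<\cdots$ as follows. Given $t_i<1$, put
$$z_i=\gamma(t_i),\qquad F=F_{t_i},\qquad\Delta=\Delta(z_i),\qquad V=(D\cap\Delta)\setminus F.$$
The components of $V$ are simply connected. Let $t^*$ be the first exit time of $\gamma$ from $\Delta$ after $t_i$, or 1 if there is none. Among the loops of $\mathcal L$ that leave $\Delta$ and have $t_i<\sigma(\ell)<t^*$, let $\ell^*$ be the first, and put $t_{i+1}=\sigma(\ell^*)$. If there is no such loop, put $t_{i+1}=t^*$.

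Given $\gamma$, the $t_i$ are stopping times for the Poisson process of loops indexed by $\sigma$. So, given $\gamma$ and $t_1,\dots,t_i$, the loops avoiding $F$ form a soup in $D\setminus F$. Let $Y_i$ be the curve $\gamma|_{[t_i,1]}$ with these loops inserted. It is a final segment of $X$.

The case $t_{i+1}=t^*<1$ has probability zero. To see this, note that the first exit point of $X$ from a fixed disc after a rational time $q$ is a.s. not in $X[0,q]$, because $X[0,q]$ meets the circle in a set of length zero. So in this case $\gamma(t^*)\notin F$. But then arbitrarily small loops surround $\gamma(t^*)$. A small enough one avoids $F$, leaves $\Delta$ and meets $\gamma$ before $t^*$, which is a contradiction.

Thus either $Y_i$ stays in $\Delta$ and $t_{i+1}=1$, or $Y_i$ first leaves $\Delta$ along $\ell^*$. Since $X$ is continuous, the exploration ends after finitely many steps. The polygon with vertices $z_0,z_1,\dots$ is within $2\varepsilon$ of $\gamma$. As $\varepsilon$ is arbitrary, it suffices to prove by induction that the law of
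$$\Sigma_i=(z_0,\dots,z_i,\ F_{t_i},\ Y_i)$$
is the same for all $\lambda$-catching curves. (We freeze $\Sigma_i$ once the exploration has ended.) This holds for $i=0$, where $Y_0=X$. Assume that it holds for $i$.

Put $S=\gamma[t_i,t_{i+1}]$, $F'=F\cup S$ and $z=z_{i+1}$. Split $Y_i$ at its first exit from $\Delta$ into $Y^-$ and $Y^+$, with $Y^+$ empty if there is no exit. If there is an exit, let $x$ be the exit point. It splits $\ell^*$ into a path $\beta$ from $z$ to $x$ and a path $\beta'$ from $x$ to $z$. Apart from its ends, $\beta$ lies in a component $U$ of $V\setminus S$. By Lemma 1, $Y^+$ first hits $F'$ at the end of $\beta'$, at the point $z$, and what follows is $Y_{i+1}$.

*The law of $\beta$.* Given $\gamma$ and $t_1,\dots,t_i$, the loop $\ell^*$ has a density with respect to $\mu$, on the loops that avoid $F$ and leave $\Delta$. This density depends only on $\sigma(\ell^*)$.

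Mark two times in $\beta$ by Lebesgue measure. Replacing the arc between them by any path in $V\setminus S$ with the same endpoints changes neither $\sigma(\ell^*)$ nor $\beta'$. By (1), given the rest of the loop, this arc is a bridge in $U$. The durations between the marks and the ends of $\beta$ are functions of the rest of the loop, so we may let them tend to 0.

We conclude that $\beta$ is a Brownian excursion in $U$, conditionally on $\gamma$, $t_1,\dots,t_{i+1}$, $\beta'$ and the two prime ends of $\beta$. Let $\mathcal G$ be generated by these data and by the loops avoiding $F'$. Then $Y^+$ is $\mathcal G$-measurable. Given $\mathcal G$, the path $\beta$ is still an excursion. The loops in $V$ that meet $S$ form a Poisson process with their original intensity, independent of $\beta$, because they play no part in the choice of $t_{i+1}$.

*A set whose law is known.* The range of $Y^-$ is the union of $S$, $\beta$ and these loops. Given $\mathcal G$, let $B$ be the range of a $\lambda$-catching curve in $U$ between the prime ends of $\beta$. We obtain it as a conformal image from the square; the map extends continuously, since $\partial U$ is locally connected. Then
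$$B\subset U\cup\{z,x\},\qquad B\cap F'=\{z\}.\tag{9}$$
If there is no exit, let $\beta$ and $B$ be empty. Put $K=S\cup B$. For compact $A\subset V$,
$$\begin{aligned}\mathbb P(Y^-\cap A=\emptyset\mid\mathcal G)&=\chi_V(S,A)\,\mathbb P(\beta\cap A=\emptyset\mid\mathcal G)\\&=\chi_V(S,A)\,\mathbb E[\chi_{V\setminus S}(B,A)\mid\mathcal G]\\&=\mathbb E[\chi_V(K,A)\mid\mathcal G].\end{aligned}$$
Now condition only on $(z_0,\dots,z_i,F,Y^+)$. The left side is then determined by the law of $\Sigma_i$. By Lemma 6, so is the conditional law of $K\cap V$. Since $K\setminus V\subset F\cup\{x\}$, the law of
$$(z_0,\dots,z_i,\ F,\ F\cup K,\ Y^+)\tag{10}$$
is the same for all $\lambda$-catching curves.

*Separating $S$ from $B$.* Let $\gamma$ be a $\lambda$-catching curve with the property of Proposition 4, and let $\tilde\gamma$ be an arbitrary one. Couple the two constructions so that the data (10) agree. It suffices to show that $F'=\tilde F'$ a.s., since $F'$ and $Y^+$ determine $z_{i+1}$ and $Y_{i+1}$. If there is no exit, both sets equal $F\cup K$. Otherwise we have
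$$F'\cup B=\tilde F'\cup\tilde B.$$

We first show that $F'\subset\tilde F'$. Suppose not. The connected set $F'$ is the union of the compact sets $F'\cap\tilde F'$ and $F'\cap\tilde B$. Each contains a point other than $\tilde z$, and they can meet only at $\tilde z$. So $\tilde z\in F'$.

Follow $Y^+$ until it first hits $\tilde F'$, which it does at $\tilde z$. By then it has completed $\beta'$. The loops inserted after $t_{i+1}$ avoid $F'$, so at that moment it is on $\gamma$. Thus $\gamma(t)=\tilde z$ for some $t\ge t_{i+1}$, and $\gamma[t_{i+1},t]$ meets $\tilde F'$ only at $\tilde z$. Therefore
$$F_t=(F'\cap\tilde F')\ \cup\ \big((F'\cap\tilde B)\cup\gamma[t_{i+1},t]\big)$$
is the union of two compact sets that meet only at $\gamma(t)$, and neither is reduced to that point. This contradicts Proposition 4.

To get equality, we compare expectations. For a compact set $E\supset F$, let $\nu(E)$ be the $\mu$-mass of the loops that avoid $F$, meet $E$ and leave $\Delta$. Given $\gamma$ and $t_1,\dots,t_i$, the loop $\ell^*$ is the first point of a Poisson process on $(t_i,t^*)$ with continuous mean function $\lambda\nu(F_t)$. The same is true for $\tilde\gamma$. Hence
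$$\lambda\,\mathbb E\,\nu(F')=\mathbb P(Y^+\ne\emptyset)=\lambda\,\mathbb E\,\nu(\tilde F').$$
Since $F'\subset\tilde F'$, we get $\nu(F')=\nu(\tilde F')<\infty$ almost surely.

Suppose that $y\in\tilde F'\setminus F'$. Then $y\in B\setminus\{z\}$, so by (9) it lies in the same component of $D\setminus F'$ as $x\in\partial\Delta$. The loops in that component which leave $\Delta$ and make a small circuit around $y$ have positive mass. They avoid $F'$ and meet the connected set $\tilde F'$. This gives $\nu(\tilde F')>\nu(F')$, which has probability zero. So $F'=\tilde F'$, and the induction is complete. ∎

## 6 Relation with loop-catchers and SLE

We can now state the main result.

**Proposition 6.** *Let $0<\lambda\le1$.*

1. *There is a random curve $\gamma_\lambda$ from $a$ to $b$, unique in law, such that inserting the loops of an independent soup of intensity $\lambda$ at their first hitting times gives a Brownian excursion from $a$ to $b$ in $D$. Its law is conformally invariant.*
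2. *Running through the inserted loops with their own durations, and spending no other time on $\gamma_\lambda$, gives the Brownian time parametrization.*
3. *Under (2), the $\lambda$-erased walk $\eta^n$ converges in law to $\gamma_\lambda$ as a curve. The convergence is joint with that of $X^n$ to $\Xi(\gamma_\lambda,\mathcal L)$.*

*Proof.* Existence follows from Proposition 3 in a square, and uniqueness is Proposition 5. Conformal images of catching curves are catching, so uniqueness gives conformal invariance.

The second claim holds in the square because $\mathcal T$ is negligible. It carries over to $D$, since conformal time changes preserve negligible sets.

For the third claim, Proposition 3 shows that every subsequential limit of $(\eta^n,X^n)$ has the form $(\gamma,\Xi(\gamma,\mathcal L))$, where $\gamma$ is $\lambda$-catching and independent of $\mathcal L$. By Proposition 5, all these limits have the same law. ∎

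For $\lambda=1$, the curve is chordal $\mathrm{SLE}_2$, by [BS26]. In general, its range $K_\lambda$ satisfies
$$\mathbb E\,\chi_D(K_\lambda,A)=\mathbb P(X\cap A=\emptyset)$$
for all compact $A\subset\overline D\setminus\{a,b\}$. By [Cai26, Theorem 1.1], this identity characterizes the Brownian loop-catcher among continua meeting $\partial D$ exactly at $a$ and $b$, and it has no solution for $\lambda>1$. So Proposition 6 covers all the intensities for which a catching curve exists.

Call the two boundary arcs between $a$ and $b$ lower and upper. By [Cai26, Theorem 1.7], the lower boundary of $K_\lambda$ is a chordal $\mathrm{SLE}_\kappa(\kappa-2)$ with force point next to $a$ on the upper arc, where
$$\lambda=\frac{(6-\kappa)(8-3\kappa)}{4\kappa},\qquad2\le\kappa<\frac83.$$

**Corollary 1.** *The planar Brownian loop-catcher is the range of $\gamma_\lambda$, and is therefore locally connected. For any countable set of intensities, the loop-catchers can be coupled inside one Brownian excursion so that $K_{\lambda'}\subset K_\lambda$ whenever $\lambda\le\lambda'$. The corresponding $\mathrm{SLE}_\kappa(\kappa-2)$ curves then lie in one Brownian trace and are ordered, those with larger $\kappa$ being lower.*

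*Proof.* Only the coupling remains to be proved. In a square, erase the same walk at all these intensities as in Proposition 2, and extract a joint subsequential limit. Inclusions of ranges pass to the limit, and Proposition 6 identifies the marginals. A conformal map gives the general case. ∎

**Remark 2.** The results of Section 2 hold for any finite Markov chain. The later sections use the Beurling estimate and conformal maps, so they do not settle the convergence of curves in three dimensions. Also, Proposition 5 concerns laws: it does not say whether $\gamma_\lambda$ is a function of the Brownian path.
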